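\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\def\mcg{\mathrm{MCG}}
\def\zwl{\mathrm{zwl}}
\def\nf{\mathrm{nf}}
\def\CL{\mathcal{CL}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\renewcommand{\theenumi}{\roman{enumi}}
\title{A linear-time solution of the word problem for mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The word problem for the mapping class group of a compact surface with marked points is shown to be solvable in linear time by a deterministic algorithm on a random access machine. Exponents of Dehn twists in the input may be written in binary. The algorithm represents a curve by a sequence of splits and shifts of train tracks, and updates this sequence in constant amortized time per generator.
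\end{abstract}

\maketitle

\section{Introduction}

A word in the generators of $\mathrm{SL}(2,\mathbb Z)$ can be evaluated in two ways. One may multiply the matrices, and then the running time is governed by arithmetic with long integers. Or one may follow the continued fraction of the image of a fixed slope. A generator changes only the beginning of a continued fraction, so the second method spends constant amortized time on each letter.

For mapping class groups, coordinates of curves take the place of matrix entries, and splitting sequences of train tracks take the place of continued fractions. The fastest solutions of the word problem so far compute coordinates. Quadratic time has long been known, for instance from L.\,Mosher's automatic structure~\cite{mosher}. I.\,Dynnikov~\cite{dyn}, extending his work with B.\,Wiest on braids~\cite{dw}, proved that for punctured surfaces quadratic time suffices even for \emph{zipped} words, in which the exponents of Dehn twists are written in binary. M.\,Bell and S.\,Schleimer~\cite{bs} answered a question of B.\,Farb~\cite{farb} by solving the word problem in time $O(\mathsf M(n)\log^2n)$, where $\mathsf M(n)$ is the cost of multiplying $n$-digit integers. Their bound is $O(n\log^3n)$ on a Turing machine. On the random access machine used in~\cite{dyn}, where $\mathsf M(n)=O(n)$, it is $O(n\log^2n)$.

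The present paper carries out the second method and obtains the optimal bound $O(n)$ on that machine, for zipped words and for all compact surfaces (Theorem~\ref{main}). When coordinates are wanted, they can be recovered in time $O(n\log n)$ (Theorem~\ref{normal}).

Applying a generator amounts to a bounded number of splits, shifts and folds at the beginning of the stored sequence. Shifts and folds can simply be recorded. For a split, one has to know whether it is a right or a left one. Since splitting sequences are far from unique, this information may lie arbitrarily deep in the stored sequence. We search for it, and then rewrite the sequence so that the required split comes first. The main point of the paper is that a long search can always be paid for by making the sequence shorter, much as in Dehn's algorithm.

Several ingredients are borrowed. The rewriting adapts the argument of D.\,Sleator, R.\,Tarjan and W.\,Thurston~\cite{stt}, who force a diagonal into a sequence of flips by means of fans. It is related to Mosher's combing~\cite{mosher} and to the projections of V.\,Disarlo and H.\,Parlier~\cite{dp}. That tracks carrying the same lamination have a common splitting is classical~\cite{ph}, and we make this uniform using the compactness results of U.\,Hamenst\"adt~\cite{h1}. Treating many turns of a spiral as one move follows~\cite{aht,dw,dyn}.

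The results are stated in Section~\ref{words}, and Section~\ref{conventions} lists the known facts that we use. Sections~\ref{polygons} and~\ref{corridors} develop the rewriting of sequences of flips. The data structure is built in Sections~\ref{lists} and~\ref{twisting}, and the theorems are proved in Section~\ref{acting}. Section~\ref{remark} mentions what is left open.

\section{Zipped words and complexity}\label{words}

Let $M$ be a compact connected surface, orientable or not, and let $\mathscr P\subset M$ be a finite set, which may be empty and may meet $\partial M$. We write $G=\mcg(M,\mathscr P)$ for the group of connected components of $\mathrm{Homeo}(M,\mathscr P)$. Following~\cite{dyn}, we call $a\in G$ \emph{a fractional power of a Dehn twist} if $a^r=b^l$ for some Dehn twist $b$ and integers $r>0$, $l$.

\begin{defi}
Let $\mathscr A\subset G$ be finite. \emph{A zipped word} in $\mathscr A$ is a sequence of pairs $(a_i,k_i)$, where $a_i\in\mathscr A$ and $k_i$ is a non-zero integer written in binary, such that $k_i=\pm1$ unless $a_i$ is a fractional power of a Dehn twist. It represents the product $a_1^{k_1}a_2^{k_2}\cdots$, and its \emph{size} is $\sum_i\log_2(|k_i|+1)$. The least size of a zipped word representing $g$ is denoted by $\zwl_{\mathscr A}(g)$.
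\end{defi}

An ordinary word of length $n$ is a zipped word of size $n$. Running times refer to a random access machine whose memory cells hold $O(\log n)$ bits, as in~\cite[Subsection~10.8]{dyn}. The group and the set $\mathscr A$ are fixed. All algorithms are deterministic, and all bounds hold in the worst case.

\begin{theo}\label{main}
For any $M$, $\mathscr P$ and $\mathscr A$ as above, one can decide in time $O(n)$ whether a zipped word of size $n$ represents the identity of $G$.
\end{theo}

In particular, this applies to closed surfaces, and to the braid group on any fixed number of strands.

\begin{theo}\label{normal}
Suppose that $\mathscr A$ generates $G$. There is an injective map $\nf$ from $G$ to binary strings such that $\nf(g)$ has length $O(1+\zwl_{\mathscr A}(g))$ and can be computed in time $O(n\log n)$ from any zipped word of size $n$ representing $g$.
\end{theo}

The generating sets of~\cite[Theorem~2.1]{dyn} are covered by both theorems, and there the bound for both tasks is $O(n^2)$. As in~\cite{dyn,bs}, the normal form is essentially a matrix of intersection numbers. Unlike~\cite{dyn}, we take only zipped words as input, and we do not treat the multiplication of two such matrices.

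\section{Conventions and standard facts}\label{conventions}

From now on $S$ is a closed oriented surface with finitely many punctures, possibly none, whose pants decompositions have at least two curves. `Bounded' means bounded in terms of $S$ and of the fixed finite sets of generators and curves. Any finite amount of information about these objects may be built into the algorithm.

Train tracks are trivalent and are considered up to isotopy. A track is \emph{complete} if it is birecurrent and its complementary regions are trigons and once-punctured monogons. A geodesic lamination is \emph{complete} if it is maximal and is a Hausdorff limit of simple closed geodesics. Let $\CL$ be the space of complete laminations, and $\CL(\tau)$ the set of those carried by $\tau$. A finite set of complete tracks $\tau$ is \emph{a covering family} if the sets $\CL(\tau)$ cover $\CL$. A measured lamination is \emph{generic} if its support is minimal and maximal.

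\begin{prop}\label{facts}
Let $\tau$ and $\tau'$ be complete tracks.
\begin{enumerate}
\item The non-negative measures on $\tau$ correspond bijectively to the measured laminations carried by $\tau$. The generic ones are dense among them, and their supports are complete. Every simple closed geodesic lies in a complete lamination.
\item The space $\CL$ is compact, and $\CL(\tau)$ is open and closed in it. Any shift of $\tau$ is complete. If $\lambda\in\CL(\tau)$, then exactly one of the two splits at a given large branch carries $\lambda$, and this split is complete.
\item If $\lambda\in\CL(\tau)\cap\CL(\tau')$, then some complete track carrying $\lambda$ is obtained from each of $\tau$ and $\tau'$ by splits and shifts.
\item For every essential simple closed curve $c$ there is a covering family $\mathscr F_c$ whose members meet an annulus around $c$ in a twist connector. This consists of $c$, divided into a large and a small branch, and one branch attached from each side. The weight of a carried curve on either attached branch is its intersection number with $c$. If the direction of the connector is reversed and the resulting track is recurrent, then it is complete.
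\end{enumerate}
\end{prop}

For (i) and (ii), see~\cite[Section~2]{h1} and~\cite[Theorem~1.7.12 and \S2.7]{ph}. In (iii), a track carried by both $\tau$ and $\tau'$ is provided by~\cite[Lemmas~3.2 and~3.3]{h1}, and the splits and shifts by~\cite[Theorem~2.4.1]{ph}. In (iv), one takes the Dehn--Thurston tracks of a pants decomposition containing $c$. They are assembled from standard pieces, and so are transversely recurrent; see~\cite[\S\S1.2, 2.6--2.8]{ph} and~\cite[Section~2]{h2}.

\section{Monotone polygons}\label{polygons}

Consider a complete track with a generic measure $\xi$. Its dual triangulation has a vertex in each complementary region (at the puncture, if there is one), an edge for each branch, and a triangle for each switch. Let $K$ be the number of triangles. The measure gives each edge a positive \emph{width}. In every triangle one side, \emph{the base}, is as wide as the other two together. The opposite corner is \emph{the apex}.

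Assign real \emph{levels} to the corners of a triangle so that the widths of the sides are the differences of the levels. The apex then has the middle level. The level sets of the affine extensions form a measured foliation representing $\xi$. Since $\xi$ is generic, no leaf has both ends at vertices. Each triangle contains exactly one prong of the foliation, which starts at its apex. We number the $K$ prongs and use the numbers as \emph{labels} of the triangles.

\emph{A polygon} is a disk glued from distinct triangles along some of their common edges, with all its vertices on the boundary. Further identifications of its sides and vertices in $S$ are disregarded. The levels extend to a function on the polygon, unique up to sign and translation, and we write $u<v$ if $u$ has a smaller level than $v$. The polygon is \emph{monotone} if its boundary consists of two \emph{chains} along which the level increases from the lowest vertex $s_-$ to the highest vertex $s_+$. Every leaf in such a polygon joins one chain to the other, so all vertices have distinct levels.

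We flip diagonals of monotone quadrilaterals only. Such a flip preserves the foliation up to isotopy. If the vertices are $a<b<c<d$, then the two triangles have apices $b$ and $c$ both before and after the flip, and they keep their labels. There are three kinds of flips, dual to the train track moves of the same names:
\begin{itemize}
\item \emph{a split} replaces $ad$ by $bc$;
\item \emph{a fold} replaces $bc$ by $ad$;
\item \emph{a shift} exchanges $ac$ and $bd$.
\end{itemize}
Splits and shifts are called \emph{forward} flips. They are the flips of edges that are the base of at least one adjacent triangle. Equivalently, the removed diagonal ends at $a$ or $d$. A forward flip never increases the largest width.

The bases after a split depend on its \emph{outcome}, that is, on which of the two apices is higher. The bases after a fold or a shift are determined by the bases before it, and the new width is a sum of two old ones. Hence, if a bounded sequence of forward flips is known to lead to a given triangulation with known bases, it can be found by searching backwards, without knowledge of the widths.

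Any four vertices of a monotone polygon span a monotone quadrilateral. So all triangulations of the polygon are available, and they represent the same foliation. \emph{The fan} at a vertex is the triangulation all of whose diagonals end there.

\begin{lemm}\label{reach}
Suppose that a triangulation of a monotone polygon with $r$ triangles has $s_-s_+$ as a diagonal or a side. Then every triangulation of the polygon can be reached from it by at most $2r$ forward flips.
\end{lemm}

\begin{proof}
Any triangulation is taken to the fan at $s_-$ by at most $r$ flips, each creating a diagonal at $s_-$. None of them is a split, so their inverses are forward. For the given triangulation these flips never remove $s_-s_+$. They therefore take place in quadrilaterals with all vertices on one chain, and so they are shifts.
\end{proof}

\begin{lemm}\label{fan}
Let a monotone polygon, possibly reduced to one edge, be triangulated by the fan at its highest vertex $b$. Change the polygon either by attaching a triangle along its base to a side, or by cutting off the triangle spanned by a vertex $u\ne b$ and its two neighbours. Then at most one forward flip produces the fan of the new polygon at $b$, together with the cut-off triangle in the second case. No flip is needed if the added or removed vertex is adjacent to $b$. The same holds for the lowest vertex in place of the highest.
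\end{lemm}

\begin{proof}
If the vertex is adjacent to $b$, the triangle in question belongs to the fan of the larger polygon. Otherwise, flip the side of attachment, which is a base, or the diagonal $ub$, which ends at the highest vertex of its quadrilateral.
\end{proof}

\section{Corridors}\label{corridors}

Let $p$ and $q$ be vertices of a monotone polygon that lie on different chains and are distinct from $s_\pm$. They divide the boundary into two arcs. The interior vertices of the arc through $s_-$ are called \emph{left}, and those of the arc through $s_+$ \emph{right}.

\begin{defi}
A triangulated monotone polygon is \emph{a corridor} with \emph{ends} $p,q$ if each of its diagonals joins a left vertex to a higher right vertex. Such diagonals are called \emph{rungs}. The corridor is \emph{simple} if $s_-s_+$ is a rung.

A diagonal $p'q'$ of the polygon, with $p'$ on the chain of $p$ and $q'$ on the chain of $q$, is \emph{decisive} if $p\leqslant p'<q'\leqslant q$ or $q\leqslant q'<p'\leqslant p$.
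\end{defi}

These notions are symmetric under exchanging $p$ with $q$, and under reversing the sign of the levels, which exchanges left with right. The triangles of a corridor form a row, from the one with apex $p$ to the one with apex $q$, and the base of each of them is a rung. Two triangles with a common base form a simple corridor, and the order of its ends is the outcome of the split.

The order of $p'$ and $q'$ can be read from any triangle containing both. So a decisive diagonal is recognized as soon as it appears, and it reveals the order of $p$ and $q$.

\begin{lemm}\label{events}
A forward flip that involves a triangle of a corridor either creates a decisive diagonal, or produces a corridor with the same ends in one of the following ways.
\begin{itemize}
\item \emph{Entry:} an outside triangle is attached along its base to a side, and this side is flipped. A left or right vertex is added.
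\item \emph{Exit:} a rung is flipped, and the new diagonal cuts off one left or right vertex, which is removed.
\item \emph{Exchange:} a rung is replaced by another rung.
\end{itemize}
\end{lemm}

\begin{proof}
Suppose that a side of the corridor is flipped. It is not the base of the triangle inside, so it is the base of the other adjacent triangle. That triangle is not in the corridor, since its base is not a rung. Its apex has a level between those of the endpoints of the side. Hence the enlarged polygon is monotone and the new diagonal is a rung.

Now let a rung $uv$, with $u$ left, be replaced by $yy'$. If $\{y,y'\}=\{p,q\}$, the new diagonal is decisive. If one of $y,y'$ is left and the other is right, then $yy'$ is a rung unless the left one is the higher. In that case they lie on different chains and both have levels between those of $p$ and $q$, so $yy'$ is decisive.

In the remaining case we may assume by symmetry that neither $y$ nor $y'$ is right. Then they are the two neighbours of $u$, and cutting off $yuy'$ leaves a monotone polygon. It is a corridor unless $p$ or $q$ has become its lowest vertex. If that happens, $yy'$ is decisive.
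\end{proof}

Fix a sequence of forward flips and a corridor in one of its triangulations. Follow the sequence from there, updating the corridor by Lemma~\ref{events}, until a decisive diagonal appears. The flips that involve triangles of the current corridor are called \emph{events}, and they form \emph{the history} of the corridor. A non-decisive event is \emph{removable} if it is
\begin{itemize}
\item an exchange, or
\item an entry or exit of a left vertex adjacent to the higher end, or
\item an entry or exit of a right vertex adjacent to the lower end.
\end{itemize}

\begin{lemm}\label{project}
Suppose that the history of a simple corridor reaches a decisive event. Then the part of the sequence from the corridor to this event, inclusive, can be rewritten as another sequence of forward flips with the same first and last triangulations, as follows. The removable events and the decisive one are deleted. Every other event is replaced by one flip. The flips that are not events are kept. At most $6K+1$ flips are inserted, at the beginning and at the end.

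If the initial corridor has two triangles, the new part begins with the split of its rung.
\end{lemm}

\begin{proof}
We may assume that $p<q$. For a corridor $Q$ of the history, the diagonal $pq$ cuts $Q$ into a left polygon, whose highest vertex is $q$, and a right polygon, whose lowest vertex is $p$. Let $\delta(Q)$ consist of $pq$, the fan of the left polygon at $q$, and the fan of the right polygon at $p$. In every triangulation of the sequence before the decisive event, retriangulate the current corridor $Q$ by $\delta(Q)$.

A flip that is not an event involves two triangles outside $Q$, so it is still valid. An exchange does not alter $\delta(Q)$. To entries and exits we apply Lemma~\ref{fan}, in the left or the right polygon. It gives no flip for a removable event and one forward flip for any other. At the beginning, $\delta(Q)$ is reached by at most $2K$ forward flips by Lemma~\ref{reach}, since the corridor is simple. If it has two triangles, one split suffices.

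It remains to pass from $\delta(Q)$, for the last corridor $Q$, to the triangulation of $Q$ produced by the decisive event. That triangulation contains a diagonal $p'q'$ with $p\leqslant p'<q'\leqslant q$. The left fan contains $s_-q$ and the right fan contains $ps_+$. So, by Lemma~\ref{reach}, at most $2K$ forward flips in all make the left polygon contain $s_-q'$, $pq'$, $q'q$, and the right polygon contain $p's_+$, $p'q$, $pp'$. Here sides count as contained, and degenerate segments are omitted.

If $p'=p$ or $q'=q$, the diagonal $p'q'$ is now present. Otherwise we obtain it by splitting $pq$. It cuts $Q$ into two monotone polygons, with extreme vertices $s_-,q'$ and $p',s_+$. Both contain the segment joining their extreme vertices. By Lemma~\ref{reach}, at most $2K$ more forward flips give the required triangulation.
\end{proof}

Once the order of $p$ and $q$ is known, the bases of $\delta(Q)$ are known. So all the new flips can be found from the history alone.

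A long history may have few removable events. The next lemma finds something else to shorten in that case. Put
$$C=7K+2,\qquad N_0=1,\qquad N_r=(2C+1)(N_{r-1}+1),\qquad R=KN_K.$$
\emph{A block} is a sequence of $R$ consecutive non-decisive events of a history. It is \emph{good} if it contains a removable event under each of the two hypotheses $p<q$ and $q<p$.

\begin{lemm}\label{block}
From a block that is not good, one can find in bounded time one of the following.
\begin{enumerate}
\item A rewriting of the sequence within the span of the block that shortens it and alters a bounded number of flips.
\item A simple corridor, situated at the beginning of the block or just after one of its events, that has at least $C$ removable events among the first $R$ events of its own history.
\end{enumerate}
\end{lemm}

\begin{proof}
After renaming the ends, the block contains no exchange, no entry or exit of a left vertex adjacent to $q$, and no entry or exit of a right vertex adjacent to $p$.

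Call a triangle of the corridor left if it contains a side of the corridor whose endpoints are left vertices or $p$. Call it right if it contains a side whose endpoints are right vertices or $q$. Each triangle is of exactly one kind. A maximal row of left triangles is a fan whose \emph{centre} is a right vertex. The path formed by its other vertices will be called its \emph{rim}. The same holds with left and right exchanged.

The events excluded above are the non-decisive flips of the rungs between these fans, and the flips of two sides: the one from $p$ to its right neighbour and the one from $q$ to its left neighbour. So, throughout the block, each fan keeps its centre and the endpoints of its rim. Each event inserts or deletes an interior vertex of one rim. Some fan has at least $N_K$ events, and by symmetry we may assume that it is a left one. Its centre $z$ is higher than all vertices of its rim. Along the rim the level first decreases and then increases, with either part possibly absent.

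We claim that there are a time interval and two vertices $a,b$, present on this rim throughout the interval, such that the neighbour of $a$ towards $b$ and the neighbour of $b$ towards $a$ each change at least $2C+1$ times. We prove by induction on $r$ that this holds whenever $N_r$ events occur between two persisting vertices that never have more than $r$ vertices between them. For $r=0$ no event can occur. For $r>0$, either the two vertices have the required property, or the neighbour of one of them changes at most $2C$ times. In the latter case this neighbour is constant during an interval containing at least $N_{r-1}$ of the events. We replace the vertex by its neighbour and apply the inductive hypothesis. This proves the claim.

Let $F$ be the part of the fan between $az$ and $bz$. During the interval these two edges are not flipped, so the only flips that involve $F$ are the entries and exits between $a$ and $b$. The rim of $F$ either has an interior minimum or is monotone. An entry preserves the type, and an exit can only change the first type into the second. Thus the interval consists of a first phase with an interior minimum, at most one transitional event, and a monotone phase. Either phase may be absent. Name the vertices so that $a<b$; their order is known to us if there is a monotone phase.

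Suppose that the monotone phase has at least $C$ events adjacent to $b$. During this phase all vertices of $F$ lie on one chain. Retriangulate $F$ throughout the phase by the triangle $abz$ and the fan at $b$ of the polygon spanned by the rim. By Lemma~\ref{fan}, the events adjacent to $b$ disappear and each of the other events of $F$ becomes one flip. By Lemma~\ref{reach}, the changes at the two ends of the phase cost at most $4K<C$ flips. This gives~(i).

Otherwise the first phase has at least $C$ events adjacent to $b$. At the beginning of the interval, $F$ is a simple corridor with ends $a,b$ and the single right vertex $z$. Its history begins with the events of the first phase, of which there are at most $R$. Those adjacent to the higher end $b$ are removable. This gives~(ii).
\end{proof}

\section{Maintaining a list of flips}\label{lists}

\subsection{The data}
We store \emph{a list} of forward flips, leading from a triangulation called \emph{the top} to one called \emph{the bottom}. The bottom is dual to a complete track and carries a non-negative integral measure $\mu$ with bounded weights. Only the combinatorial types of the top and the bottom, with their labels and bases, and the weights of $\mu$ on the bottom are stored explicitly. Read backwards, the list defines a linear map from measures on the bottom to measures on the top.

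For $\xi$ we may take any generic measure on the bottom. The algorithms never see $\xi$, so what is proved about them holds for all choices at once. In particular, the rewritings of Section~\ref{corridors} do not change the linear map.

A forward flip can be \emph{appended} at the bottom. For a split, we choose an outcome whose track is complete and carries $\mu$. Such an outcome exists by Proposition~\ref{facts}, applied to a generic measure close to $\mu$, and it is found in a finite table. The weights of $\mu$ remain bounded. Appending restricts the choice of $\xi$, so it invalidates nothing that was done before.

\emph{A cylinder} is an annulus formed by two triangles glued along a common base and along one more side. Its boundary edges have the same width $m$, and its interior edges have widths $w+m$ and $w$. If $w>m$, splitting the base creates an edge of width $w-m$. The result is the image of the cylinder under a Dehn twist about its core, with the same labels and bases. Such a split is \emph{regular}. \emph{A run} consists of $t\geqslant2$ consecutive regular splits of one cylinder.

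The list is stored as a sequence of \emph{records}, each describing a single flip or a run. A record contains the two labels, the sides being flipped, the outcome, and, for a run, the binary \emph{counter} $t$. It says nothing about the other triangles. \emph{The length} of the list is the number of records.

\begin{lemm}\label{run}
If a split belonging to a run is an event of a history, and is not the last split of the run, then it is decisive.
\end{lemm}

\begin{proof}
Suppose not. A split is not an entry, so it is an exchange or an exit. After it, the two triangles again have a common base, different from the new edge. After an exchange they would share two rungs, which is impossible in a polygon. After an exit, one of them would be in the corridor and the other would not, although the base of the first is a rung.
\end{proof}

So a history meets a run only at its decisive event. To delete that event we decrease the counter by one.

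We keep the records in the structure of P.\,Dietz and D.\,Sleator~\cite{ds}. It supports insertion next to a given record, deletion, and comparison of the positions of two records, each in constant amortized time. Each record also belongs to two doubly linked lists, one for each of its labels.

\emph{A cursor} for a set of triangles consists of a position in the list and, for each of their labels, a pointer to the last record with this label before that position, or to the head of the label's list. The next record involving one of the triangles is found by a bounded number of comparisons. If that record involves a new label, it supplies the pointer for this label. Records involving only labels of the cursor can be inserted or deleted at its position in constant amortized time. A cursor remains valid if the list is changed only after its position. Consequently a history can be read, and rewritten as in Lemma~\ref{project}, in constant amortized time per event. The flips that are not events are never visited.

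Counters will only be decreased, either by a bounded amount or by another counter that is then discarded. Comparing and subtracting takes time proportional to the number of digits of the smaller number, plus the length of the borrow. Each step of a borrow destroys a zero digit, and a subtraction creates at most one more zero than the smaller number has digits. So all arithmetic with counters takes time linear in the number of subtractions plus the total initial number of digits. We count it separately.

Call an operation \emph{cheap} if it takes amortized time at most $C'(C'+\ell-\ell')$, where $\ell,\ell'$ are the lengths of the list before and after it and $C'$ is a constant. By telescoping, $r$ cheap operations starting from the empty list take time $O(r)$.

\subsection{Flipping the top}
A fold or a shift of the top is performed by putting its inverse at the front of the list, which is cheap. The following is the main technical statement.

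\begin{prop}\label{split}
There is a cheap operation that, given a common base of two triangles of the top, finds the outcome of its split and replaces the top by the result.
\end{prop}

\begin{proof}
We define a recursive procedure, whose argument is a simple corridor with a cursor. It reads the history of the corridor block by block, according to the following rules.
\begin{enumerate}
\item If no further event is found in the list, append flips of the base of the triangle with apex $p$ until a decisive one occurs. Each of the others is an exit, so at most $K$ flips are appended. Then go to~(ii).
\item On reaching the decisive event, rewrite the whole history by Lemma~\ref{project}, and return.
\item On completing a block that is good, or is the first block of this call, \emph{accept} it and read on.
\item On completing any other block, \emph{reject} it and apply Lemma~\ref{block}. Either perform the rewriting that the lemma provides, or call the procedure for the corridor that it provides. Then resume reading from the beginning of the rejected block.
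\end{enumerate}
We call the procedure for the two given triangles at the top. When it returns, the list begins with the required split. We report the outcome and remove this record.

The changes caused by a rejected block all lie after the beginning of that block. So the blocks accepted by a call, and its saved cursors, are intact until that call executes~(ii).

Suppose that a call accepts $j$ blocks besides the first. Each of them contains a removable event, whatever the order of the ends turns out to be. Steps (i) and (ii) of the call add at most $7K+1=C-1$ records. So they change the length of the list by at most $C-1-j$. If the call is an inner one, its first $R$ events include at least $C$ further removable events by Lemma~\ref{block}. These have not been disturbed, because the first block is always accepted. So for an inner call the change is at most $-1-j$.

The procedure terminates. Indeed, before the outermost call finishes, the list changes only through rewritings in~(iv) and completions of inner calls, and each of these shortens it. So there are finitely many such changes. After the last of them, the procedure only accepts blocks and starts inner calls, which accept their first blocks. The beginning of the current block thus keeps advancing through a finite list.

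Let $J$ be the total number of accepted blocks other than first ones, and let $I$ be the total number of rejected blocks. Each rejected block leads either to a shortening or to one inner call. Therefore $\ell'\leqslant\ell+C-I-J$. There are at most $I+1$ calls. Each spends bounded time on each block it reads, complete or not, including the share of that block in the final rewriting. So the running time is $O(1+I+J)$, and the operation is cheap.
\end{proof}

\section{Twisting}\label{twisting}

In this section $\mu$ is assumed to represent a simple closed curve.

\begin{prop}\label{twist}
Suppose that we are given a cylinder in the top, one of the two Dehn twists $D$ about its core, and a positive integer $k$ in binary. There is a cheap operation, creating $O(\log(k+1))$ digits of counters, that does one of the following.
\begin{enumerate}
\item It replaces the top by its image under $D^k$ or $D^{k+1}$, and reports which. The two triangles again form a cylinder, possibly with the other interior edge as the base.
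\item It establishes that the curve $\mu$ is disjoint from the core, and replaces the top by its image under some power of $D$, with the same bases.
\end{enumerate}
\end{prop}

\begin{proof}
Lift the levels to the universal cover of the cylinder. Both boundary lines are monotone, and the deck translation adds $m$ to the levels. \emph{The signed width} of an edge crossing the annulus is the difference of the levels of its ends, taken in a fixed order. Number these edges $e_i$, $i\in\mathbb Z$, so that $D(e_i)=e_{i+1}$ and the top contains $e_0,e_1$. With a suitable choice of sign, $e_i$ has signed width $\theta-im$ for some $\theta$.

Applying $D$ is the flip from $\{e_i,e_{i+1}\}$ to $\{e_{i+1},e_{i+2}\}$. As $i$ grows, these flips are at first regular splits. Then come one split that is not regular, one fold, and after that the inverses of regular splits. The two triangles form a cylinder at all times except just before that one fold. If we would stop at that moment, we do the fold as well. Any number of inverses of regular splits is performed by putting one record at the front of the list. So we only have to perform regular splits quickly, until either $k$ of them are done or a non-regular one occurs. Assume, then, that $e_0$ and $e_1$ have positive signed widths.

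\smallskip\noindent\emph{Following the annulus.}
We follow an annulus $W$ down the list, starting with the cylinder. It will be glued from distinct triangles, and both boundary lines of its universal cover will be monotone. Call a triangulation of $W$ \emph{positive} if all its crossing edges have positive signed width. In a positive triangulation the bases are determined by the topological picture, and each base is an interior edge of $W$. A common base of two triangles is a crossing edge, and a widest edge is a crossing edge.

As in Lemma~\ref{events}, a flip involving a triangle of $W$ is either a flip of an interior edge, or a flip of a boundary edge that is the base of an outside triangle. In the latter case we first attach that triangle to $W$. We also add it to all triangulations of $W$ considered so far. Thus every such flip takes place inside $W$. Call it \emph{negative} if it creates a crossing edge of negative signed width. This is visible from its outcome.

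Let $\delta_0$ be the initial triangulation of the cylinder, extended by the attached triangles, and let $\delta$ be the current triangulation of $W$. We maintain a path $\Pi$ of forward flips through positive triangulations, from $D^j\delta_0$ to $\delta$, where $j\geqslant0$. No two triangulations on $\Pi$ will lie in the same orbit of $D$. The number of orbits is bounded, and hence so is the length of $\Pi$. We store $\Pi$ up to the action of $D$, and the counter $k-j$.

Suppose that the next flip is not negative and produces $\delta'$. If its orbit is new, we extend $\Pi$. Otherwise $\delta'=D^i\delta''$ for some $\delta''$ on $\Pi$, with $i$ bounded. We have $i\geqslant0$, since $D^{-1}$ increases the largest width in $W$ and forward flips do not. We replace $\Pi$ by the image under $D^i$ of its part up to $\delta''$, and $j$ by $j+i$. The new path is valid. Indeed, $\delta'$ and $\delta''$ have corresponding bases, and the path read backwards consists of folds and shifts, in which each new width is a sum of positive ones.

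Suppose that the next record is a run of $t$ splits whose first split is not negative. Its two triangles have a common base both before and after that split. So they share two crossing edges of $W$, and each split of the run acts as $D$. We take $\min(t,k-j)$ of these splits and add this number to $j$, replacing $\Pi$ by its image.

Let $B$ be a sufficiently large constant, exceeding in particular all the values of $i$ above. We stop as soon as $k-j\leqslant B$, or the next flip involving $W$ is negative, or the list has no further flip involving $W$. Then $j\leqslant k$.

\smallskip\noindent\emph{Rewriting.}
Delete all the flips that were taken, and insert $\Pi$ at the position where we stopped. Before this position, $W$ is now triangulated by $D^j\delta_0$, less the triangles not yet attached. The other flips there involve no triangle of $W$, so they remain valid. The new top is the old one after $j$ regular splits. Every record that was read has been deleted, except possibly the last, and a bounded number have been inserted. So this step is cheap.

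\smallskip\noindent\emph{Finishing.}
Using Proposition~\ref{split}, perform up to $B$ more splits of the cylinder, stopping if the total reaches $k$ or a split is not regular. We check that one of these two things happens unless we are in case~(ii). This is clear if we stopped because $k-j\leqslant B$.

Suppose that we stopped at a negative flip. In any triangulation of $W$, the signed widths of the crossing edges differ by at most $2m$, and triangulations related by a flip share a crossing edge. Since $\Pi$ has bounded length, the crossing edges of $D^j\delta_0$ have widths $O(m)$. So fewer than $B$ further splits are regular.

Finally, suppose that we reached the end of the list. Since $\mu$ has bounded weights on the bottom and $\Pi$ has bounded length, $\mu$ has bounded weights on the cylinder of the new top. A regular split decreases the weights of both interior edges by the weight of a boundary edge, and the weights remain non-negative integers. If $B$ regular splits occur, the boundary edges therefore have weight zero. Then the curve $\mu$ is disjoint from the core, up to isotopy, and we are in case~(ii).
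\end{proof}

\section{Acting on curves}\label{acting}

\subsection{Following a curve}
We say that the list \emph{encodes} a curve $\eta\subset S$ \emph{on} a complete track $\tau$ if we are given a homeomorphism $h$ from the triangulated surface to $S$ that takes the top, with its bases, to the dual of $\tau$, and takes the curve $\mu$ to $\eta$. We store only $\tau$, which will range over a finite set, and the induced labelling of its dual triangulation. The map $h$ may reverse orientation.

\begin{lemm}\label{change}
Fix a complete track $\tau$ and a covering family $\mathscr F$. There is a cheap operation that turns a list encoding a curve on $\tau$ into a list encoding the same curve on a member of $\mathscr F$.
\end{lemm}

\begin{proof}
By Proposition~\ref{facts}(iii), every $\lambda\in\CL(\tau)$ is carried by a complete track $\sigma$ that can be reached by splits and shifts both from $\tau$ and from a member of $\mathscr F$. By Proposition~\ref{facts}(ii), finitely many of the sets $\CL(\sigma)$ cover $\CL(\tau)$. Fix these tracks and the two paths to each of them.

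Try the paths from $\tau$ in turn, performing their flips on the top. If a split has an outcome different from the one in the path, undo the attempt by folds and shifts. If a path is completed, follow the second path backwards from $\sigma$ to a member of $\mathscr F$, again by folds and shifts. This is a bounded number of cheap operations.

Some attempt succeeds. Otherwise, choose $\xi$ on the bottom after all the attempts. This choice is valid for all of them. The support of $h(\xi)$ is carried by one of the tracks $\sigma$, and hence by every track on the path to it. By Proposition~\ref{facts}(ii), the outcomes found in that attempt were those of the path, a contradiction.
\end{proof}

\begin{prop}\label{curve}
Fix a curve $\gamma$, a covering family $\mathscr F$, and a finite set of mapping classes of $S$, which may reverse orientation. Let $g$ be given by a zipped word of size $n$ in this set, in which only Dehn twists have exponents other than $\pm1$. Then in time $O(n)$ one can construct a list encoding $g(\gamma)$ on a member of $\mathscr F$, and decide whether $g(\gamma)=\gamma$.
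\end{prop}

\begin{proof}
Start with the empty list, whose bottom is dual to a member of $\mathscr F$ carrying $\gamma$, and let $\mu$ be the measure of $\gamma$. Read the word from right to left. Suppose that the list encodes $\eta$ on $\tau\in\mathscr F$ by means of $h$.

For a letter $a$ with exponent $\pm1$, the same list encodes $a^{\pm1}(\eta)$ on $a^{\pm1}(\tau)$ by means of $a^{\pm1}h$. We return to $\mathscr F$ by Lemma~\ref{change}.

For the $k$th power of a Dehn twist $T$ about an essential curve $c$, we first pass to a member $\tau$ of $\mathscr F_c$. Its twist connector is dual to a cylinder. Apply Proposition~\ref{twist} so as to move the top by $h^{-1}T^{-k}h$, possibly with one extra twist. In case~(i), the map $T^kh$ takes the curve $\mu$ to $T^k(\eta)$. It takes the new top to the dual of $\tau$, or of $\tau$ with its connector reversed, up to one application of $T^{\pm1}$. These tracks form a finite set, and those that occur are complete by Proposition~\ref{facts}(iv). In case~(ii) we have $T(\eta)=\eta$, so the new list encodes $T^k(\eta)$ on $\tau$. In both cases we return to $\mathscr F$ by Lemma~\ref{change}.

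Altogether we perform $O(n)$ cheap operations and create $O(n)$ digits of counters. This takes time $O(n)$.

By Proposition~\ref{facts}(i), we have $g(\gamma)=\gamma$ if and only if the final track carries $\gamma$ and $\mu$ has the same weights on it as $\gamma$. The latter weights are bounded by a constant. Transport $\mu$ from the bottom to the top, record by record. The largest weight never decreases on the way, so we answer `no' as soon as it exceeds that constant. A run adds $t$ times the boundary weight of its cylinder to two edges. So it either changes nothing, or has bounded $t$, or ends the computation. Thus the test takes time $O(n)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{proof-main}
First consider zipped words on $S$ as in Proposition~\ref{curve}. Fix two curves $\gamma_1,\gamma_2$ that fill $S$. The mapping classes fixing both form a finite group. The mapping class group of $S$ is residually finite~\cite{grossman,fm}, and this remains true when orientation-reversing classes are included. So there is a homomorphism $\rho$ to a finite group that is injective on this finite subgroup. Then $g=1$ if and only if $g(\gamma_1)=\gamma_1$, $g(\gamma_2)=\gamma_2$ and $\rho(g)=1$. The first two conditions are checked by Proposition~\ref{curve}. The third is checked in linear time by reducing the exponents modulo the order of the finite group.

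Now let $G=\mcg(M,\mathscr P)$. If $G$ is finite, we evaluate the word directly in the same way, so assume that it is infinite. Glue a once-punctured disk to each boundary circle of $M$, remove $\mathscr P$, and call the result $M^\circ$. Extending homeomorphisms by coning gives a homomorphism from $G$ to the mapping class group of $M^\circ$. It is injective. Indeed, the arcs into which $\mathscr P$ cuts $\partial M$ are essential and pairwise non-isotopic in $M^\circ$, so an isotopy from an extension to the identity can be chosen to preserve them. We have $\chi(M^\circ)<0$ unless $M^\circ$ is the closed torus. In that case we puncture it once, which does not change the group.

Choose a finite characteristic cover $S\to M^\circ$ of large enough degree, with $S$ orientable, so that $S$ is as in Section~\ref{conventions}. Every mapping class lifts to $S$. Moreover, $g=1$ if and only if a lift of $g$ is isotopic to a deck transformation. To see the non-trivial implication, note that $g$ then induces an automorphism of $\pi_1(M^\circ)$ that agrees with an inner one on a subgroup of finite index. Roots in this group are unique, so the automorphism is inner, and $g=1$ by~\cite{epstein}.

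For each fractional power of a Dehn twist $a\in\mathscr A$, fix $r>0$ such that $a^r$ has a lift that is a product of powers of Dehn twists about disjoint curves. Write $a^k=a^{k_0}(a^r)^{k_1}$ with $0\leqslant k_0<r$. Lifting letter by letter, we obtain in time $O(n)$ a zipped word of size $O(n)$ on $S$, of the kind considered above, that represents a lift $\widetilde g$ of $g$. It remains to test whether $d\widetilde g=1$ for one of the finitely many deck transformations $d$.\qed

\subsection{Proof of Theorem~\ref{normal}}
We keep the notation of Subsection~\ref{proof-main}. Fix finitely many curves $c_i$ on $S$ such that a curve is determined by its intersection numbers with them~\cite{flp}. A mapping class $\widetilde g$ is determined by $\rho(\widetilde g)$ together with the matrix of intersection numbers of the curves $c_i$ with $\widetilde g(\gamma_1)$ and $\widetilde g(\gamma_2)$. Let $\nf(g)$ be the lexicographically least encoding of these data over the lifts of $g$. This map is injective.

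To compute one intersection number, apply Proposition~\ref{curve} with $\mathscr F=\mathscr F_{c_i}$. By Proposition~\ref{facts}(iv), the number is one of the weights of $\mu$ on the top. The list has $O(n)$ records. Each acts on weights by an integral matrix of bounded dimension, whose entries have $O(1)$ digits for a single flip and $O(\log t)$ digits for a run. So these matrices have $O(n)$ digits in total.

Multiply them along a balanced binary tree, as is done for matrix groups in~\cite{bs}. The tree has $O(\log n)$ levels, and each level holds $O(n)$ digits. On our machine integers can be multiplied in linear time~\cite[\S4.3.3]{knuth}, so the total time is $O(n\log n)$. The result has $O(n)$ digits. Applying this to a zipped word of least size gives the bound on the length of $\nf(g)$.\qed

\section{A concluding remark}\label{remark}

The algorithm jumps between records that are far apart in the list, and so it makes essential use of random access. We do not know whether linear time is possible on a multitape Turing machine, and we do not improve the bound of~\cite{bs} in that model. Also, our constants come from the pigeonhole argument in Lemma~\ref{block} and the compactness argument in Lemma~\ref{change}, whereas those of~\cite{bs} are polynomial in the Euler characteristic. It would be interesting to have an algorithm that is linear in the size of the word and polynomial in the complexity of the surface.

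\end{document}
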